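\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mfr}[1]{\mathfrak{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsim}{\lessapprox}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumdash}{\sideset{}{'}\sum}

\title{Explicit exponents in S\'ark\"ozy's theorem for shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A\subseteq[N]$ be a set in which no two elements differ by $p-1$ with $p$ prime. Using the recent zero-free half-plane for Dirichlet $L$-functions, we show that $|A|=O_\eps(N^{13/16+\eps})$. Under the generalised Riemann hypothesis we obtain $|A|=O_\eps(N^{5/7+\eps})$.
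\end{abstract}

\maketitle

\section{Introduction}
S\'ark\"ozy~\cite{Sar78} proved in 1978 that a subset of $[N]:=\{1,\dots,N\}$ whose differences avoid the shifted primes $p-1$ has $o(N)$ elements. We prove the following quantitative forms of his theorem.

\begin{theorem}\label{main1}
Suppose that no two elements of $A\subseteq[N]$ differ by $p-1$ with $p$ prime. Then $|A|=O_\eps(N^{13/16+\eps})$ for every $\eps>0$.
\end{theorem}

\begin{theorem}\label{main2}
If the generalised Riemann hypothesis (GRH) holds for Dirichlet $L$-functions, then the bound in Theorem~\ref{main1} improves to $|A|=O_\eps(N^{5/7+\eps})$.
\end{theorem}

Write $\mathrm H(\sigma)$ for the statement that no Dirichlet $L$-function vanishes in $\Re(s)>\sigma$. The only non-classical input to Theorem~\ref{main1} is $\mathrm H(7/8)$, which we quote from a recent preprint of OpenAI~\cite{OAI26}. A proof of GRH was announced by Alp\"oge~\cite{Alp26} in November 2026. It would make Theorem~\ref{main2} unconditional, but we keep GRH as a hypothesis.

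S\'ark\"ozy's bound was improved by Lucier~\cite{Luc08}, by Ruzsa and Sanders~\cite{RS08} and by Wang~\cite{Wan20}, who reached $|A|=O(N\exp(-c(\log N)^{1/3}))$. Green~\cite{Gre24} then obtained a power saving $|A|=O(N^{1-c})$, in which Thorner and Zaman~\cite{TZ24} showed that one can take $c=10^{-18}$. Under GRH the best exponent known to us is $11/12+\eps$, also due to Green (see~\cite[Section 1]{Gre24}). Gu and Nguy\^en~\cite{GN26} recently gave another proof of a power saving under GRH.

Both theorems are consequences of a counting result.

\begin{theorem}\label{counting}
Assume either $\mathrm H(\sigma)$ for some $17/20\le\sigma<1$, and put $\vartheta=3/8+\sigma/2$, or GRH, and put $\vartheta=5/7$. Let $\eps>0$ and let $N$ be sufficiently large. If $A\subseteq[N]$ and $|A|\ge N^{\vartheta+\eps}$, then $a-a'+1$ is prime for at least $N^{-\eps}|A|^2$ pairs $(a,a')\in A^2$.
\end{theorem}

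These exponents are presumably far from the truth. The largest known examples, due to Ruzsa~\cite{Ruz84}, have size $N^{o(1)}$, and this is expected to be the correct order. We do not reach the first natural barrier either, which is the exponent $2/3$. Applied to the set $\{n\le N:\|n\theta\|\le N^{-c}\}$, a smaller exponent would give primes $p\le N$ with $\|(p-1)\theta\|\le2N^{-c}$ for some $c>1/3$, whereas Matom\"aki's record~\cite{Mat09} for $\|p\theta\|$ is $1/3$.

We use Green's idea of multiplying $\Lambda(n+1)$ by a weight which makes its Fourier coefficients at rationals non-negative. In his argument the weight must treat all denominators up to $N/|A|$, and this is expensive. Our first ingredient removes the expense. We pass to a large subset of $A$ which does not concentrate on any subprogression, and we show that for such a set the denominators exceeding $N^{\eps}$ contribute very little. A weight of level $N^\eps$ then suffices.

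Even under GRH, the known pointwise bounds for exponential sums over primes do not go below $N^{3/4}$. Our second ingredient is a Type II estimate for an arbitrary difference set which gains from averaging over frequencies. Frequencies which cluster around fractions with a common denominator are treated using GRH, and the others by the geometry of numbers. Harman's sieve~\cite{Har07} then gives the exponent $5/7$.

Section~\ref{sec:zeros} lists the facts about $L$-functions that we need, and Section~\ref{sec:spread} bounds the main term from below. Sections~\ref{sec:major} and~\ref{sec:minor} treat the major and minor arcs, and Section~\ref{sec:sieve} contains the sieve. The proofs are completed in Section~\ref{sec:proof}. Sections~\ref{sec:minor} and~\ref{sec:sieve} are not needed for Theorem~\ref{main1}.

\section{Notation}
Put $e(\theta):=e^{2\pi i\theta}$, $\mb T:=\mb R/\mb Z$ and $\widehat f(\theta):=\sum_{n\in\mb Z}f(n)e(-n\theta)$. The distance from $\theta$ to $\mb Z$ is $\|\theta\|$, the divisor function is $\tau$, and the set of primes is $\mathcal P$. A starred sum runs over reduced residues. The Ramanujan sum $c_q(n):=\sum^*_{a\,(q)}e(an/q)$ satisfies $|c_q(n)|\le(q,n)$. Following Heath-Brown~\cite{HB85}, we put
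$$\Lambda_Y(n):=\sum_{q\le Y}\frac{\mu(q)}{\phi(q)}c_q(n).$$
The Gauss sum of a character $\chi$ is denoted by $\mfr g(\chi)$, so that
\begin{equation}\label{gauss}
e(n/q)=\frac1{\phi(q)}\sum_{\chi\,(q)}\mfr g(\overline\chi)\chi(n)\quad\text{if }(n,q)=1.
\end{equation}

Throughout, $X$ is a large parameter. Implied constants may depend on fixed exponents such as $\eps,\eta,\delta,\kappa,\sigma$, but not on sets or frequencies. We write $U\lsim V$ if $U=O_\eps(X^\eps V)$ for every $\eps>0$. A quantity is \emph{negligible} if it is $O_C(X^{-C})$ for every $C$.

The letter $x$ denotes a number with
$$X/\Delta\le x\le4X,\qquad\Delta:=\exp\big(\log X/\sqrt{\log\log X}\big)\lsim1.$$
A smooth function $u$ is \emph{tame} if it is supported in $[x/4,x]$ and $u^{(j)}\lsim X^{-j}$ for each $j\ge0$. In that case $\widehat u(\beta)\lsim X(1+X\|\beta\|)^{-j}$ for each $j$, and so $\int_{\mb T}|\widehat u|\lsim1$. We fix a smooth $w\ge0$, supported in $[1/4,1]$, with $\sum_{k\in\mb Z}w(y/2^k)=1$ for $y>0$. The function $w_x(y):=w(y/x)$ is tame.

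\section{Zeros of Dirichlet $L$-functions}\label{sec:zeros}
In view of the following result, Theorem~\ref{counting} implies Theorem~\ref{main1}.

\begin{theorem}[OpenAI~\cite{OAI26}]
No Dirichlet $L$-function, including $\zeta(s)$, has a zero with $\Re(s)>7/8$.
\end{theorem}

Let $N(\alpha,T,\chi)$ count the zeros $\rho$ of $L(s,\chi)$ with $\Re(\rho)\ge\alpha$ and $|\Im(\rho)|\le T$. Zeros are always counted with multiplicity.

\begin{prop}[Huxley~\cite{Hux75}, Jutila~{\cite[Theorem 1]{Jut77}}]\label{density}
Let $\eps>0$, $q,Q\ge1$ and $T\ge2$. For $0\le u\le1/2$ we have $\sum_{\chi\,(q)}N(1-u,T,\chi)\ll(qT)^{(12/5+\eps)u}$. For $0\le u\le1/5$ we have
$$\sum_{\chi\,(q)}N(1-u,T,\chi)\ll(qT)^{(2+\eps)u},\qquad\sum_{q\le Q}\ \sum_{\chi\,(q)\ \mathrm{primitive}}N(1-u,T,\chi)\ll(Q^2T)^{(2+\eps)u}.$$
\end{prop}

For a fixed smooth function $W$ with compact support in $(0,\infty)$, put
$$I(s,\beta):=\int_0^\infty W(y/x)y^{s-1}e(-\beta y)\,dy.$$

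\begin{lemma}\label{integral}
Let $|\Re(s)|\le1$, $t=\Im(s)$ and $T=1+X|\beta|$. For fixed $\eta,C>0$ we have $I(s,\beta)\ll(X+T+|t|)^{-C}$ unless $X^{-\eta}\le(1+|t|)/T\le X^\eta$. Moreover $I(s,\beta)\lsim X^{\Re(s)}T^{-1/2}$.
\end{lemma}
\begin{proof}
The first assertion follows by repeated integration by parts. The second follows from the first and the second derivative test, which gives $I(s,\beta)\ll x^{\Re(s)}(1+|t|)^{-1/2}$.
\end{proof}

Let $\chi$ have modulus at most $X$, and let $1_\chi$ be $1$ if $\chi$ is principal and $0$ otherwise. For $|\beta|\le1$ the explicit formula (see~\cite[Section 5.5]{IK04}) reads
\begin{equation}\label{explicit}
\sum_n\Lambda(n)\chi(n)W(n/x)e(-\beta n)=1_\chi I(1,\beta)-\sum_\rho I(\rho,\beta)+O(X^{o(1)}),
\end{equation}
where $\rho$ runs over the non-trivial zeros of $L(s,\chi)$. Under GRH the explicit formula also gives, for $X^{1/20}\le P\le X^2$ and $|t|\le X^2$,
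\begin{equation}\label{grh}
\sum_p\chi(p)p^{it}W(p/P)=1_\chi\int W(y/P)\frac{y^{it}}{\log y}\,dy+O(P^{1/2}X^{o(1)}).
\end{equation}

\section{Spread sets}\label{sec:spread}
In this section we pass to a well-distributed subset of $A$ and show that its difference set correlates with $\Lambda_Y$. Fix $0<\kappa<1$.

\begin{definition}
A set $S\subseteq\mb Z$ is \emph{spread}, with parameters $d$ and $X$, if it lies in a progression $P_0$ with even common difference $d$ and $X/d$ terms, if $|S|\ge X^{5/7}$, and if $|S\cap P|\le(|P|/|P_0|)^\kappa|S|$ for every progression $P\subseteq P_0$.
\end{definition}

Spread subsets are found by a familiar maximality argument; compare~\cite{ALWZ21}.

\begin{lemma}\label{find}
If $A\subseteq[N]$ and $|A|\ge4N^{5/7+\kappa}$, then $A$ has a spread subset $S$ with $|S|\ge|A|/(2N^\kappa)$ and $|S|\le X\le2N$.
\end{lemma}
\begin{proof}
Let $P_0$ maximise $|A\cap P|/|P|^\kappa$ among the progressions $P\subseteq[N]$ with even common difference, and let $S=A\cap P_0$. Comparing $P_0$ with the two parity classes gives $|S|\ge|A|/(2N^\kappa)$. In particular $|P_0|\ge2$, so $X=d|P_0|\le2N$ and $|S|\ge X^{5/7}$. The last condition holds by maximality.
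\end{proof}

From now on $S$ is spread, and $F(n):=|S|^{-2}\#\{(s,s')\in S^2:s-s'=n\}$. Thus $F$ is even, has total mass $1$, and is supported on multiples of $d$ with $|n|\le X-d$. Also $0\le\widehat F\le1$ and $F(n)\le F(0)=\int\widehat F=1/|S|$. For $\xi\in\mb T$ we define
$$\av g_\xi:=\sum_nF(n)e(\xi n)g(n+1).$$
If $u$ is finitely supported, then Fourier inversion gives
\begin{equation}\label{inversion}
\av u_\xi=\int_{\mb T}\widehat u(\theta)e(\theta)\widehat F(\theta+\xi)\,d\theta,\qquad\av{ug}_\xi=\int_{\mb T}\widehat u(\beta)e(\beta)\av g_{\xi+\beta}\,d\beta.
\end{equation}

Our goal is the following lower bound.

\begin{prop}[The main term]\label{main term}
Fix $0<y\le1/5$ and $\eps>0$, and let $Y=X^y$. If $X$ is sufficiently large, then there are $x\in[X/\Delta,4X]$ and $\xi\in\mb T$ such that $|\av{w_x\Lambda_Y}_\xi|\ge X^{-\eps}$.
\end{prop}

The key step is a bound for $\mathcal E_q(\xi):=\sum^*_{a\,(q)}\widehat F(a/q+\xi)$. It exploits the fact that sums of fractions with nearly coprime denominators rarely coincide. This principle is familiar from work on square differences~\cite{PSS88,BM22,GS24}.

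\begin{lemma}\label{energy}
Let $1\le Q\le X^{2/3}$ and $\xi\in\mb T$. Then
$$\frac1Q\sum_{\substack{Q\le q<2Q\\(q,d)=1}}\mathcal E_q(\xi)\lsim1.$$
If $Q\ge X^\eta$ for a fixed $\eta>0$, then the left-hand side is $O(X^{-c})$ for some $c=c(\kappa,\eta)>0$.
\end{lemma}
\begin{proof}
Write $S=s_0+dB$ with $B\subseteq[X/d]$. Let $\mb E$ denote an average over $B$, and let $f(\theta):=\mb E_be(-b\theta)$. Since $\widehat F(\theta)=|f(d\theta)|^2$, it suffices to bound
$$\mathcal E:=\frac1Q\sum_{Q\le q<2Q}\ \sumstar_{a\,(q)}|f(a/q+d\xi)|^2.$$
If $X^{1/3}\ll Q'\ll X^{2/3}$, then the large sieve inequality~\cite[Theorem 7.11]{IK04} gives, for any $\xi'$,
\begin{equation}\label{large sieve}
\sum_{q\le Q'}\ \sumstar_{a\,(q)}|f(a/q+\xi')|^2\le\frac{X+Q'^2}{|S|}\ll Q'X^{-1/21}.
\end{equation}
We may therefore assume that $Q<X^{1/3}$.

For $Q\le q<2Q$ put
$$G_q(z):=\frac1Q\sumstar_{a\,(q)}f(a/q+d\xi)e(az/q)=\frac1Q\mb E_b\,e(-bd\xi)c_q(z-b),$$
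and let $G=\sum_qG_q$. Then $\mathcal E=\mb E_z\,e(zd\xi)G(z)$. Let $z\in B$ and $h<2Q$. For $n\ne0$ we have $\sum_{q<2Q,\,h\mid q}(q,n)\le2Q(h,n)\tau(n)/h$. As $S$ is spread, a residue class modulo $r\le X/d$ contains at most $2r^{-\kappa}|B|$ elements of $B$, and so $\mb E_b(h,z-b)\le2\sum_{r\mid h}r^{1-\kappa}$. Treating $b=z$ separately, we obtain
\begin{equation}\label{pointwise}
G^{(h)}(z):=\sum_{q:\,h\mid q}|G_q(z)|\lsim h^{-\kappa}+\frac Q{h|B|}\ll h^{-\kappa}.
\end{equation}
The case $h=1$ gives $\mathcal E\lsim1$, and also $\sum_hG^{(h)}(z)=\sum_q\tau(q)|G_q(z)|\lsim1$.

Now let $Q\ge X^\eta$, and let $j$ be the least even integer with $Q^j\ge X^{1/3}$. Then $j=O_\eta(1)$ and $Q^j\le X^{2/3}$. By H\"older's inequality $\mathcal E^j\le\mb E_z\,G(z)^{j/2}\overline{G(z)}^{j/2}$. Expand the product as a sum over $(q_1,\dots,q_j)$, and let $V=X^{1/(84j^2)}$. By \eqref{pointwise}, the tuples in which two entries have greatest common divisor exceeding $V$ contribute
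$$\ll\mb E_z\,G^{(1)}(z)^{j-2}\sum_{h>V}G^{(h)}(z)^2\lsim V^{-\kappa}.$$

The other tuples contribute $\mb E_z\sum_\alpha H_\alpha e(\alpha z)$, where $\alpha=\sum_i\pm a_i/q_i\in\mb T$ has denominator $r\le(2Q)^j$. We claim that each $\alpha$ has $\lsim V^{2j^2}$ such representations. Indeed, $q_i$ divides $r\prod_{k\ne i}q_k$, so it divides $rm_i$, where $m_i=\prod_{k\ne i}(q_i,q_k)\le V^j$. This leaves $\lsim V^j$ choices for $q_i$. If two representations have the same denominators, then the two values of $a_i/q_i$ differ by a multiple of $1/m_i$. This leaves at most $V^j$ choices for $a_i$, and the claim follows.

The Cauchy--Schwarz inequality now gives $\sum_\alpha|H_\alpha|^2\lsim V^{2j^2}(\mathcal E/Q)^j\lsim V^{2j^2}Q^{-j}$. By \eqref{large sieve} with $Q'=(2Q)^j$,
$$\mb E_z\sum_\alpha H_\alpha e(\alpha z)=\sum_\alpha H_\alpha\overline{f(\alpha)}\lsim V^{j^2}X^{-1/42}=X^{-1/84}.$$
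Hence $\mathcal E^j\lsim V^{-\kappa}+X^{-1/84}$.
\end{proof}

\begin{lemma}\label{tail}
Let $\mathcal Q$ be the set of $q$ whose largest divisor coprime to $d$ is at most $X^{2/3}$. Then $\sum_{q\in\mathcal Q}|\av{c_q}_\xi|/\phi(q)\lsim1$ for all $\xi$. For fixed $\eta>0$, the terms with $q>X^\eta$ contribute $O(X^{-c})$ for some $c=c(\kappa,\eta)>0$.
\end{lemma}
\begin{proof}
Write $q=q_0q_1$, where $q_1$ is the divisor in question. If $d\mid n$ then $c_{q_0}(n+1)=\mu(q_0)$. Hence $\av{c_q}_\xi=0$ unless $q_0\mid d$, and $|\av{c_q}_\xi|\le\mathcal E_{q_1}(\xi)$. If $q>X^\eta$, then $q_0$ or $q_1$ exceeds $X^{\eta/2}$. Both assertions now follow from Lemma~\ref{energy} and the bound $\tau(d)\lsim1$.
\end{proof}

The local factors in the next proof are a variant of those of Green~\cite[Section 3]{Gre24}.

\begin{proof}[Proof of Proposition~\ref{main term}]
For a prime $p$ put $\lambda_p(n):=-c_p(n+1)/(p-1)$, and for odd $p$ put
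$$\gamma_p(n):=2\cdot1_{p\mid n}-1_{p\mid n+1}-1_{p\mid n-1},\qquad\upsilon_p(n):=\Big(1-\frac1p\Big)(1+2\cdot1_{p\mid n}-1_{p\mid n-1})-1.$$
Extend these multiplicatively to squarefree indices. Since $1+\lambda_p(n)=\frac p{p-1}1_{p\nmid n+1}$, we have
\begin{equation}\label{local}
(1+\lambda_p)\upsilon_p=\gamma_p-\lambda_p,\qquad\gamma_p(n)=\frac1p\sum_{a=1}^{p-1}\big(2-2\cos(2\pi a/p)\big)e(an/p).
\end{equation}
Let $D=X^\eta$, where $0<\eta<\min(y,\eps)$ is small in terms of $\kappa$ and $y$. A dashed sum runs over squarefree integers coprime to $d$; these are odd. Put
$$\Gamma:=\sumdash_{q\le D}\gamma_q,\qquad\Upsilon:=\sumdash_{r\le D}\upsilon_r.$$

By \eqref{local}, $\Gamma$ is an even trigonometric polynomial with non-negative coefficients and constant term $1$. As $\widehat F\ge0$, it follows that $\sum_nF(n)\Gamma(n)\ge1$. For even $n$ with $0<|n|\le X$ we have $|\Gamma(n)|\le\tau(n^3-n)^2=\Delta^{o(1)}$, and $F(0)\Gamma(0)\lsim D/|S|$. Since $S$ is spread, $\sum_{|n|\le X/\Delta}F(n)\le3\Delta^{-\kappa}$. Thus $\sum_{|n|\le X/\Delta}F(n)|\Gamma(n)|=o(1)$. By evenness and the pigeonhole principle, there is a power of two $x\in[X/\Delta,4X]$ such that
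\begin{equation}\label{positive}
[\Gamma]\gg1/\log X,\qquad\text{where }[g]:=\sum_nF(n)w_x(n+1)g(n).
\end{equation}

Next we compare $\Gamma$ with $\Upsilon\Lambda_Y(\cdot+1)$. Fix $r$ occurring in $\Upsilon$, and consider the squarefree numbers $q=q_0r's$ with $q_0\mid d$, $r'\mid r$, $s\le Y$ and $(s,rd)=1$. They lie in $\mathcal Q$ and include all squarefree $q\le Y$. For $d\mid n$, the sum of $\lambda_q(n)=\mu(q)c_q(n+1)/\phi(q)$ over them is
$$\frac d{\phi(d)}\prod_{p\mid r}(1+\lambda_p(n))\sumdash_{s\le Y,\,(s,r)=1}\lambda_s(n).$$
The function $\upsilon_r$ is a trigonometric polynomial whose coefficients have $\ell^1$-norm at most $\tau(r)^2$. So Lemma~\ref{tail}, \eqref{inversion} and \eqref{local} give
$$[\Upsilon\Lambda_Y(\cdot+1)]=\frac d{\phi(d)}\sumdash_{r\le D}\ \sumdash_{s\le Y,\,(s,r)=1}\Big[\lambda_s\prod_{p\mid r}(\gamma_p-\lambda_p)\Big]+O(DX^{-c})$$
with $c=c(\kappa,y)>0$. We take $\eta<c$ and group the terms according to $q=rs$.

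If $q\le D$, then every factorisation of $q$ occurs, and the functions in the group add up to $\gamma_q$. If $q>D$, then they add up to a combination of the functions $e(an/q)$, $(a,q)=1$, with coefficients $\lsim1/q$. By Lemma~\ref{energy} and \eqref{inversion}, the groups with $q>D$ contribute $O(X^{-c'})$ in total, for some $c'>0$. Hence $|[\Upsilon\Lambda_Y(\cdot+1)]|\gg1/\log X$ by \eqref{positive}. The coefficients of $\Upsilon$ have $\ell^1$-norm $\lsim D$, so one of its frequencies $\xi$ has the required property.
\end{proof}

\section{Major arc estimates}\label{sec:major}
We need one estimate for each case of Theorem~\ref{counting}. The first uses a variant of Green's approximant to $\Lambda$ from~\cite[Part II]{Gre24}. We include only those zeros whose total contribution is small pointwise.

\begin{prop}\label{approximant}
Assume $\mathrm H(\sigma)$ with $17/20\le\sigma<1$. Fix $0<\eta<1/4$ and let $Y=X^{1/5}$. There is a function $E$ with $E(n)\lsim X^{-4\eta(1-\sigma)}$ for $x/4\le n\le x$ such that the Fourier transform of $w_x(\Lambda-\Lambda_Y-E)$ is $\lsim X^{3/8+\sigma/2+\eta}$ everywhere.
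\end{prop}
\begin{proof}
For a primitive character $\chi$ of conductor $f$ and a multiple $r=fk$ of $f$, let $\chi_r$ be the induced character modulo $r$. Put $C_\chi(b,r):=\chi_r(-b)\mfr g(\overline{\chi_r})/\phi(r)$. We have $|\mfr g(\overline{\chi_r})|\le f^{1/2}$, and this Gauss sum vanishes unless $(k,f)=1$. When $(k,f)=1$, the Chinese remainder theorem gives $|\sum_b\chi_r(b)e(bn/r)|\le f^{1/2}(k,n)$.

Write $\gamma=\Im(\rho)$. Let $\mathcal Z$ consist of the pairs $(\chi,\rho)$ with $\chi$ primitive, $L(\rho,\chi)=0$, $\Re(\rho)\ge4/5$ and $f(1+|\gamma|)\le X^{1/4-\eta}$. Define
$$E(n):=-\sum_{(\chi,\rho)\in\mathcal Z}n^{\rho-1}\sum_{\substack{f\mid r\\r(1+|\gamma|)\le X^{3/8}}}\ \sumstar_{b\,(r)}C_\chi(b,r)e(bn/r).$$
The sum over $r$ and $b$ is $\lsim\sum_{k\le X}(k,n)/k\lsim1$. By Proposition~\ref{density} and a dyadic decomposition in $f$, there are $\lsim X^{(1-4\eta)u}$ pairs in $\mathcal Z$ with $\Re(\rho)\ge1-u$. There are none if $u<1-\sigma$, and the bound on $E$ follows.

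Given $\theta$, write $\theta=a/q+\beta$ with $(a,q)=1$, $q\le X^{3/5}$ and $|\beta|\le1/(qX^{3/5})$. Take $W=w$ in Section~\ref{sec:zeros}. By Poisson summation and Lemma~\ref{integral}, a term of $\Lambda_Y+E$ with frequency $b/r$ contributes negligibly to the transform of $w_x(\Lambda_Y+E)$ at $\theta$ unless $\|\theta-b/r\|\le X^{-5/8+1/100}/r$. As $r\le X^{3/8}$, this forces $\|a/q-b/r\|<1/(qr)$, so $b/r=a/q$. If $q>X^{2/5}$ there are no such terms, and $\widehat{w_x\Lambda}(\theta)\lsim Xq^{-1/2}+X^{4/5}+(Xq)^{1/2}\ll X^{4/5}$ by Vinogradov's estimate~\cite[Theorem 13.6]{IK04}.

Suppose then that $q\le X^{2/5}$. Let $T=1+X|\beta|$, so that $qT\le2X^{2/5}$. By \eqref{gauss} and \eqref{explicit},
$$\widehat{w_x\Lambda}(\theta)=\frac{\mu(q)}{\phi(q)}I(1,\beta)-\sum_{f\mid q}\ \sum_{\chi\,(f)\ \mathrm{primitive}}C_\chi(a,q)\sum_\rho I(\rho,\beta)+O(X^{1/2}).$$
The first term is cancelled by $\Lambda_Y$ if $q\le Y$, and is $\lsim X^{4/5}$ otherwise. The function $E$ cancels the pairs in $\mathcal Z$ with $q(1+|\gamma|)\le X^{3/8}$. Among the remaining zeros we may assume that $1+|\gamma|=X^{o(1)}T$, by Lemma~\ref{integral}. Sort them into $\lsim1$ classes, in each of which $f$ is fixed and $\max(\Re(\rho),1/2)=1-u+O(1/\log X)$. A class of $\mathcal N$ zeros contributes
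$$\lsim X^{1-u}\frac{(fT)^{1/2}}{qT}\mathcal N\le X^{1-u}(fT)^{-1/2}\mathcal N.$$
We bound $\mathcal N$ by Proposition~\ref{density}, distinguishing three kinds of zero.
\begin{enumerate}[(i)]
\item If $\Re(\rho)<4/5$, then $\mathcal N\lsim(fT)^{5u/2}$. Since $u\ge1/5$ and $fT\le2X^{2/5}$, the contribution is $\lsim X^{4/5}$.
\item If $\Re(\rho)\ge4/5$ but $(\chi,\rho)\notin\mathcal Z$, then $\mathcal N\lsim(fT)^{2u}$ and $X^{1/4-\eta}\lsim fT$. The contribution is $\lsim X^{7/8-u/2+\eta}\lsim X^{3/8+\sigma/2+\eta}$.
\item If $(\chi,\rho)\in\mathcal Z$, then $\mathcal N\lsim(fT)^{2u}$, $fT\lsim X^{1/4}$ and $X^{3/8}\lsim qT$. The contribution is $\lsim X^{3/4}$.
\end{enumerate}
Since $3/8+\sigma/2\ge4/5$, this proves the proposition.
\end{proof}

Under GRH we need to treat more general functions than $\Lambda$.

\begin{definition}
An \emph{almost-prime weight} is a sum of $O(1)$ functions of the form
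$$g(n)=u(n)\sum_{p_1^{e_1}\cdots p_k^{e_k}=n}G(\log p_1,\dots,\log p_k).$$
Here $u$ is tame, the $e_i$ are fixed positive integers, and the primes $p_i$ need not be distinct. The function $G$ is smooth, its partial derivatives of each order $j\ge0$ are $\lsim1$, and it vanishes unless every $p_i\ge X^{1/15}$.
\end{definition}

\begin{prop}\label{major}
Assume GRH. Let $g$ be an almost-prime weight and fix $\eta>0$. Put
$$P_q(\beta):=\frac1{\phi(q)}\sum_ng(n)c_q(n)e(-\beta n)\quad\text{if }|\beta|\le X^{\eta-1},$$
and $P_q(\beta):=0$ otherwise. Let $1\le q,T\le X^{2/3}$. Then $P_q(\beta)\lsim X/q$, and
\begin{gather}
\widehat g(a/q+\beta)-P_q(\beta)\lsim(XqT)^{1/2}\quad\text{if }(a,q)=1\text{ and }|\beta|\le T/X,\label{major sup}\\
\sumstar_{a\,(q)}\int_{|\beta|\le T/X}|\widehat g(a/q+\beta)-P_q(\beta)|^2\,d\beta\lsim qT.\label{major mean}
\end{gather}
\end{prop}
\begin{proof}
The bound on $P_q$ follows from $\sum_{n\le x}(q,n)\le x\tau(q)$. Sorting $n$ according to $h=(n,q)$ and using \eqref{gauss}, we have
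$$\widehat g(a/q+\beta)=\sum_{hr=q}\frac1{\phi(r)}\sum_{\chi\,(r)}\chi(-a)\mfr g(\overline\chi)\widehat{g_{h,\chi}}(\beta),\qquad g_{h,\chi}(n):=g(n)1_{h\mid n}\chi(n/h).$$
If $(n,q)=h$ then $c_q(n)/\phi(q)=\mu(r)/\phi(r)$. So for $|\beta|\le X^{\eta-1}$ the principal characters contribute exactly $P_q(\beta)$. It suffices to prove that
\begin{equation}\label{twist}
\sup_\beta|\widehat{g_{h,\chi}}(\beta)|\lsim(XT)^{1/2},\qquad\int|\widehat{g_{h,\chi}}(\beta)|^2\,d\beta\lsim T,
\end{equation}
where $\beta$ ranges over $|\beta|\le T/X$, with $|\beta|>X^{\eta-1}$ if $\chi$ is principal. Indeed $|\mfr g(\overline\chi)|\le r^{1/2}$, so \eqref{major sup} then follows from the triangle inequality, and \eqref{major mean} from orthogonality in $a$.

Let $\mathcal D(t):=\sum_ng_{h,\chi}(n)n^{-it}$. For a small fixed $\eps>0$, let $\mathcal T$ be the set of $t$ with $|t|\le X^\eps T$, and with $|t|\ge X^{\eta/2}$ if $\chi$ is principal. We claim that $\mathcal D(t)\lsim X^{1/2}$ on $\mathcal T$. Only $O(1)$ primes $p\ge X^{1/15}$ divide $q$. Fix which of the variables $p_i$ take such values, and fix those values; this decides whether $h\mid n$. A smooth dyadic partition and Fourier inversion separate the other variables at a cost $\lsim1$. They introduce twists $p_i^{iv_i}$, and up to a negligible error $|v_i|\le X^{\eta/4}$. A variable of size $P$ now contributes $\lsim P^{e_i/2}$. This is trivial if $e_i\ge2$. If $e_i=1$ it follows from \eqref{grh}, whose main term is absent or negligible. The claim follows.

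Choose $W$ equal to $1$ on $[1/4,1]$. Mellin inversion gives $\widehat{g_{h,\chi}}(\beta)=\frac1{2\pi}\int\mathcal D(t)I(it,\beta)\,dt$. By Lemma~\ref{integral}, for $\beta$ in our range this differs negligibly from $\int\Xi(y)e(-\beta y)\,dy$, where
$$\Xi(y):=\frac{W(y/x)}{2\pi y}\int_{\mathcal T}\mathcal D(t)y^{it}\,dt.$$
Plancherel's theorem in the variable $\log y$ gives $\|\Xi\|_2^2\ll x^{-1}\int_{\mathcal T}|\mathcal D|^2\lsim X^\eps T$. Also $\|\Xi\|_1\ll x^{1/2}\|\Xi\|_2$. As $\eps$ is arbitrary, these two bounds imply \eqref{twist}.
\end{proof}

\section{Minor arc estimates}\label{sec:minor}
Let $Q_0:=X^{3/7}$, and define
$$\mfr N(q,Q):=\{\theta\in\mb T:\|q\theta\|\le Q/X\},\qquad\mfr M:=\bigcup_{q\le Q_0}\mfr N(q,Q_0),\qquad\mfr m:=\mb T\setminus\mfr M.$$
The set $\mfr M$ is the disjoint union of the arcs $|\theta-a/q|\le Q_0/(qX)$ with $q\le Q_0$ and $(a,q)=1$.

\begin{definition}
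Consider a function $u(n)\sum_{kl=n}\alpha_k\beta_l$ with $u$ tame and $\alpha_k,\beta_l\lsim1$. It is of \emph{Type I} if $\beta_l=1$ for all $l$ and $\alpha$ is supported on $k\lsim X^{4/7}$. It is of \emph{Type II} if $\beta$ is supported in $(M/2,M]$, where either $X^{5/14}\lsim M\lsim X^{3/7}$, or $X^{2/7}\lsim M\lsim X^{3/7}$ and $\beta$ is supported on primes. A function is \emph{decomposable} if it is a linear combination of functions of these types whose coefficients have $\ell^1$-norm $\lsim1$, or an average of such combinations.
\end{definition}

\begin{prop}[Minor arc estimate]\label{minor}
Assume GRH, and suppose that $|S|\ge X^{5/7+\delta}$ for a fixed $\delta>0$. If $g$ is a decomposable almost-prime weight, then for all $\xi$
$$\int_{\mfr m}\widehat g(\theta)e(\theta)\widehat F(\theta+\xi)\,d\theta\lsim X^{-\delta/2}.$$
\end{prop}

We work with the measure $d\nu:=X\widehat F(\theta+\xi)\,d\theta$. Its density is at most $X$, and its total mass is
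$$R:=X/|S|\le X^{2/7-\delta}.$$
The first lemma depends on the non-negativity of $F$ as well as that of $\widehat F$.

\begin{lemma}\label{fibres}
For $1\le G\le X^{1/2}$ we have $\sum_{h\le G}\sup_\zeta\nu\{\theta:\|h\theta-\zeta\|\le G/X\}\lsim G$.
\end{lemma}
\begin{proof}
Let $K=\lfloor X/(2G)\rfloor$. The Fej\'er kernel $K^{-1}\sum_{|k|<K}(1-|k|/K)e(kz)$ is non-negative, and it is $\gg1$ for $\|z\|\le G/X$. Since $|\int e(n\theta)\,d\nu|=XF(n)$, the term indexed by $h$ is $\ll G\sum_kF(kh)$. The sum is therefore $\ll G^2F(0)+G\sum_{n\ne0}F(n)\tau(n)\lsim G$.
\end{proof}

We now remove the clusters of frequencies. Start with $\mfr L=\mfr m$. As long as there are $q\le Q\le X^{4/7}$ with $\nu(\mfr L\cap\mfr N(q,Q))>Q/Q_0$, delete the \emph{cluster} $\mfr L\cap\mfr N(q,Q)$ from $\mfr L$. Necessarily $Q>Q_0$, so each cluster has mass greater than $1$ and the process stops. The final set $\mfr L\subseteq\mfr m$ satisfies
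\begin{equation}\label{light}
\nu(\mfr L\cap\mfr N(q,Q))\le Q/Q_0\quad\text{whenever }q\le Q\le X^{4/7}.
\end{equation}
Define
$$J(M):=\iint_{\mfr L^2}\#\big\{(l,l')\in\mb Z^2\setminus\{0\}:|l|,|l'|\le M,\ \|l\theta-l'\theta'\|\le M/X\big\}\,d\nu(\theta)\,d\nu(\theta'),$$
and let $J'(M)$ be the same integral with $l$ and $l'$ restricted to positive primes. We bound these by the geometry of numbers, which Maynard~\cite{May19} used for a similar purpose in his work on primes with restricted digits.

\begin{lemma}\label{lattice}
For $1\le M\lsim X^{3/7}$ we have
$$J(M)\lsim X^{5/14-\delta}M+X^{-\delta}M^2,\qquad J'(M)\lsim RM+R^2+X^{-\delta}M^2.$$
\end{lemma}
\begin{proof}
All integrals are over $\mfr L$ and with respect to $\nu$. Given $\theta,\theta'$, the lattice
$$\{(l,\,l',\,X(l\theta-l'\theta'-k)):l,l',k\in\mb Z\}$$
has covolume $X$. Let $1\le\lambda_1\le\lambda_2\le\lambda_3$ be its successive minima for the supremum norm. By Minkowski's second theorem $\lambda_1\lambda_2\lambda_3\asymp X$, so the number of non-zero lattice points in $[-M,M]^3$ is
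\begin{equation}\label{points}
\ll\frac M{\lambda_1}+\frac{M^2}{\lambda_1\lambda_2}+\frac{M^3}X.
\end{equation}
The last term integrates to $\lsim X^{-2\delta}M^2$.

\emph{The middle term.} Suppose that $2\lambda_1\lambda_2\le Q\le X^{4/7}$. Take independent lattice vectors $v_i=(l_i,l_i',z_i)$ of norm $\lambda_i$ for $i=1,2$, and let $q=|l_1l_2'-l_2l_1'|$. The lattice vectors $l_2'v_1-l_1'v_2$ and $l_2v_1-l_1v_2$ have norm at most $Q$, and they have the forms $(\pm q,0,*)$ and $(0,\pm q,*)$. A non-zero lattice vector $(0,0,*)$ has norm at least $X$. So $(l_1,l_1')\ne(0,0)$, the two vectors are not both zero, and $q\ne0$. Thus $1\le q\le Q$ and $\theta,\theta'\in\mfr N(q,Q)$.

For $\theta\in\mfr m$, the plane lattice $\{(q,X(q\theta-k))\}$ has covolume $X$ and first minimum greater than $Q_0$. So $\theta\in\mfr N(q,Q)$ for $\ll Q/Q_0+Q^2/X\ll Q/Q_0$ values of $q\le Q$. By \eqref{light}, the pairs with $2\lambda_1\lambda_2\le Q$ have measure $\ll R(Q/Q_0)^2$. A dyadic decomposition gives
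$$\iint\frac1{\lambda_1\lambda_2}\ll\frac{RX^{4/7}}{Q_0^2}+\frac{R^2}{X^{4/7}}\ll X^{-\delta}.$$
Writing $Z:=\iint\lambda_1^{-1}$, we conclude that
\begin{equation}\label{J}
J(M)\lsim MZ+X^{-\delta}M^2\qquad(1\le M\lsim X^{3/7}).
\end{equation}

\emph{Prime variables.} If $\lambda_2\le M$, then the middle term of \eqref{points} dominates the first. If $\lambda_2>M$, then the lattice points in the cube lie on a line through the origin, so at most one of them has distinct positive primes as its first two coordinates. These points contribute at most $R^2$ to $J'(M)$. The points with $l=l'$ contribute $\lsim RM$ by Lemma~\ref{fibres}. This proves the second assertion.

\emph{The first term.} It remains to show that $Z\lsim X^{5/14-\delta}$. We do this by composing two short relations and applying \eqref{J} to the result. Let $1\le H\le X^{3/14}$, and let $\mathcal K(H)$ be the measure of the pairs with $\lambda_1\le H$. For such a pair a shortest vector has $ll'\ne0$, because $\theta,\theta'\in\mfr m$. Hence $\mathcal K(H)\le\int\mathcal A$, where
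$$\mathcal A(\theta):=\sum_{0<|l|,|l'|\le H}\nu\{\theta'\in\mfr L:\|l\theta-l'\theta'\|\le H/X\}.$$
By the Cauchy--Schwarz inequality,
$$\mathcal K(H)^2\le R\int\mathcal A^2\le R\iint\sum_{l_1,l_1',l_2,l_2'}\nu(\mathcal B)\,d\nu(\theta_1)\,d\nu(\theta_2),$$
where $\mathcal B$ is the set of $\theta$ with $\|l_i\theta-l_i'\theta_i\|\le H/X$ for $i=1,2$. Write $h=(l_1,l_2)$ and $l_i=hk_i$. Consider the terms with $K/2<\max(|k_1|,|k_2|)\le K$, where $K\le2H$ is a power of two. Then $h\le2H/K$.

If $\mathcal B$ is non-empty, then eliminating $\theta$ gives $\|k_2l_1'\theta_1-k_1l_2'\theta_2\|\le2KH/X$. So $(k_2l_1',k_1l_2')$ is one of the pairs counted by $J(2KH)$, and each such pair arises from $\lsim1$ quadruples $(k_1,k_2,l_1',l_2')$.

If $\theta,\tilde\theta\in\mathcal B$ and $z$ is a real representative of $h(\theta-\tilde\theta)$, then $|k_iz-j_i|\le2H/X$ for some integers $j_i$. Hence $|k_2j_1-k_1j_2|\le4H^2/X<1$, and since $(k_1,k_2)=1$ the number $j_1/k_1=j_2/k_2$ is an integer. It follows that $\|h(\theta-\tilde\theta)\|\le4H/(KX)$. For a fixed quadruple, Lemma~\ref{fibres} with $G=4H/K$ therefore gives $\sum_h\nu(\mathcal B)\lsim H/K$.

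Since $2KH\le4X^{3/7}$, these two observations and \eqref{J} yield
$$\mathcal K(H)^2\lsim R\max_K\frac HKJ(2KH)\lsim RH^2(Z+X^{3/7-\delta}).$$
A dyadic decomposition in $\lambda_1$ now gives
$$Z\lsim R^2X^{-3/14}+\max_{H\le X^{3/14}}\mathcal K(H)/H\lsim X^{5/14-\delta}+(RZ)^{1/2}.$$
Hence $Z\lsim X^{5/14-\delta}+R\ll X^{5/14-\delta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{minor}]
We must show that $\int_{\mfr m}\widehat g(\theta)e(\theta)\,d\nu\lsim X^{1-\delta/2}$.

Let $\mfr C\subseteq\mfr m\cap\mfr N(q,Q)$ be a cluster. Its points have the form $a/q'+\beta$ with $q'\mid q$, $(a,q')=1$ and $|\beta|\le T/X$, where $T=Q/q$. Apply Proposition~\ref{major} with $\eta=1/20$. At a point of $\mfr m$ we have $P_{q'}(\beta)=0$ unless $q'>X^{1/3}$, so $P_{q'}(\beta)\lsim X^{2/3}$. By \eqref{major mean}, the Cauchy--Schwarz inequality and the bound $Q<Q_0\nu(\mfr C)$,
$$\int_{\mfr C}|\widehat g|\,d\nu\lsim X^{2/3}\nu(\mfr C)+(\nu(\mfr C)XQ)^{1/2}\ll X^{5/7}\nu(\mfr C).$$
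The clusters are disjoint, so together they contribute $\lsim X^{5/7}R\le X^{1-\delta}$.

On $\mfr L$ we use only decomposability, so we may assume that $g$ is of Type I or II. For $\theta\in\mfr m$, Dirichlet's theorem gives a reduced fraction $a/q$ with $|\theta-a/q|\le q^{-2}$ and $X^{3/7}<q\le X^{4/7}$. If $g$ is of Type I, then \cite[Lemma 13.7]{IK04} and partial summation give $\widehat g(\theta)\lsim X/q+X^{4/7}+q\ll X^{4/7}$, which is more than enough.

If $g$ is of Type II, then we remove $u(kl)$ by Mellin inversion, retaining the condition $k\le8X/M$. Let $V\ge0$ be a Schwartz function with $V\ge1$ on $[0,8]$ whose Fourier transform on $\mb R$ is supported in $[-1,1]$. By the Cauchy--Schwarz inequality and Poisson summation,
$$\Big|\sum_{k\le8X/M}\sum_l\alpha_k\beta_l\int_{\mfr L}e((1-kl)\theta)\,d\nu\Big|^2\lsim\frac XM\sum_{k\in\mb Z}V\Big(\frac{kM}X\Big)\Big|\sum_l\beta_l\int_{\mfr L}e((1-kl)\theta)\,d\nu\Big|^2\lsim\frac{X^2}{M^2}J(M).$$
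We may replace $J$ by $J'$ if $\beta$ is supported on primes. In both cases Lemma~\ref{lattice} shows that the right-hand side is $\lsim X^{2-\delta}$.
\end{proof}

\section{A minorant for the primes}\label{sec:sieve}
Our Type II range is too short to decompose $1_{\mathcal P}$, so we construct a minorant by Harman's method~\cite{Har07}. We say that $g$ has \emph{density} $v$ if $v$ is tame and $\widehat g(\beta)=\widehat v(\beta)+O(X^{39/40})$ for $|\beta|\le X^{-199/200}$.

\begin{prop}\label{minorant}
Assume GRH. There are real functions $\Psi\le1_{\mathcal P}$ and $\psi\ge1/(25\log x)$ on $[x/4,x]$ such that $w_x\Psi$ is a decomposable almost-prime weight with density $w_x\psi$.
\end{prop}

To make the weights smooth, we perturb the sizes of the primes at random. Let the $U_p$ be independent random variables with a common smooth density supported in $(0,1)$, and put
$$t_p:=14(\log p-U_p)/\log x.$$
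These numbers are almost surely distinct, and for the moment we regard them as fixed. Let $\Phi(n,y)=1$ if $n$ is an integer all of whose prime factors satisfy $t_p\ge y$, and let $\Phi(n,y)=0$ otherwise. On $[x/4,x]$ we have $1_{\mathcal P}=\Phi(\cdot,7)$.

For $D\subseteq\{t_1>\dots>t_j\ge1\}$ write $s_j=t_1+\dots+t_j$ and $D^+:=\{(\mathbf t,t):\mathbf t\in D,\ 1\le t<t_j\}$. Define two functions of $n$ by
$$\Sigma(D):=\sum_{(t_{p_1},\dots,t_{p_j})\in D}\Phi\Big(\frac n{p_1\cdots p_j},t_{p_j}\Big),\qquad\Sigma_1(D):=\sum_{(t_{p_1},\dots,t_{p_j})\in D}\Phi\Big(\frac n{p_1\cdots p_j},1\Big).$$
Buchstab's identity states that $\Sigma(D)=\Sigma_1(D)-\Sigma(D^+)$. We write $g\equiv g'$ if $w_x(g-g')$ is decomposable, uniformly in the $U_p$.

\begin{lemma}\label{good}
We have $\Sigma(D)\equiv0$ if $s_j\in[5,6]\cup[8,9]$ on $D$, or if $j=1$ and $D\subseteq[4,6]$. We also have $\Phi(\cdot,1)\equiv0$, and $\Sigma_1(D)\equiv0$ if $s_j\le8$ on $D$.
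\end{lemma}
\begin{proof}
Let $m=p_1\cdots p_j$, so that $x^{s_j/14}\le m\le e^jx^{s_j/14}$. In the first assertion either $m$ or $n/m$ lies in a Type II range. The two variables are linked by a single inequality, which compares a real function of one with a real function of the other. Replace the $X^{O(1)}$ values of these functions by their ranks. The inequality then says that a difference of two integers lies in an interval, and the Fourier expansion of that interval separates the variables at a cost $O(\log X)$.

For the second assertion, in which we allow $m=1$, let $K=e^{8}x^{4/7}\ge m$. Write $\Phi(n/m,1)=\sum_{r\mid n/m}\mu(r)$, where $r$ is composed of primes with $t_p<1$. The terms with $mr\le K$ are of Type I. In the other terms, let $q_1>q_2>\cdots$ be the prime factors of $r$, and let $i$ be least such that $k=mq_1\cdots q_i>K$. Then $k\le eKx^{1/14}$, so $x^{5/14}\ll n/k\le x^{3/7}$. The sum over the rest of $r$ is the indicator that $n/k$ has no prime factor $p<q_i$ with $t_p<1$. This is again a single inequality, which we separate as before.
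\end{proof}

\begin{proof}[Proof of Proposition~\ref{minorant}]
By Buchstab's identity and Lemma~\ref{good},
$$1_{\mathcal P}=\Phi(\cdot,1)-\Sigma([1,7))\equiv-\Sigma([1,4))-\Sigma((6,7)).$$
Let $C_1=[1,4)$. For $j\ge2$, let $C_j$ and $D_j$ be the parts of $C_{j-1}^+$ on which $s_j<5$ and $s_j>6$ respectively. Then $\Sigma(C_{j-1})\equiv-\Sigma(C_j)-\Sigma(D_j)$, and $C_5$ is empty. Hence
$$-\Sigma([1,4))\equiv\Sigma(D_2)-\Sigma(D_3)+\Sigma(D_4)-\Sigma(D_5).$$
Next, $-\Sigma((6,7))\equiv\Sigma((6,7)^+)$. Let $C$ be the part of $(6,7)^+$ on which $s_2<8$ and $t_1+2t_2\le9$. Then $8<s_3<9$ on $C^+$, so $\Sigma(C)\equiv0$. Thus $-\Sigma((6,7))\equiv\Sigma(D_1)$, where
$$D_1:=\{(t_1,t_2):6<t_1<7,\text{ and either }9-t_1<t_2<t_1\text{ or }(9-t_1)/2<t_2<8-t_1\}.$$
As $s_j\le8$ on $D_3$ and $D_5$, the function
\begin{equation}\label{Psi}
\Psi_U:=1_{\mathcal P}-\Sigma(D_1)-\Sigma(D_2)-\Sigma(D_4)-\sum_{j=3,5}\big(\Sigma_1(D_j)-\Sigma(D_j)\big)
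\end{equation}
satisfies $\Psi_U\equiv0$ and $\Psi_U\le1_{\mathcal P}$. Let $\Psi$ be its expectation. Then $\Psi\le1_{\mathcal P}$ and $w_x\Psi$ is decomposable.

If the distinct prime factors of $n$ are $p_1,\dots,p_k$, then $\Psi_U(n)=\Omega_k(t_{p_1},\dots,t_{p_k})$. Here $\Omega_k$ is bounded, symmetric, independent of $x$ and locally constant off finitely many hyperplanes, and it vanishes unless all its arguments are at least $1$. Taking the expectation amounts to a convolution with a smooth function. So $\Psi(n)=G_k(\log p_1,\dots,\log p_k)$, where $G_k$ has bounded derivatives of each order and vanishes unless all $p_i\ge x^{1/14}$. Removing the distinctness of the $p_i$ by inclusion--exclusion, we see that $w_x\Psi$ is an almost-prime weight.

The integers which are not squarefree contribute $O(x^{13/14})$ to $\widehat{w_x\Psi}(\beta)$. In what remains, we replace each sum over primes by an integral, using $\pi(y)=\operatorname{li}(y)+O(y^{1/2}\log y)$ and partial summation. The error is $\lsim X^{27/28}(1+X|\beta|)$. Hence $w_x\Psi$ has density $w_x\psi$, where
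$$\psi(y):=\sum_{k\le14}\frac1{k!}\int_{v_1+\dots+v_k=\log y}G_k(v_1,\dots,v_k)\frac{dv_1\cdots dv_{k-1}}{v_1\cdots v_k}.$$

It remains to bound $\psi$ from below. Let $\omega$ be Buchstab's function, extended by $0$ on $(0,1)$, and put
$$b(s,y):=\frac{14}y\,\omega\Big(\frac sy\Big)=14\sum_{k\ge1}\frac1{k!}\int_{\substack{t_1+\dots+t_k=s\\t_i\ge y}}\frac{dt_1\cdots dt_{k-1}}{t_1\cdots t_k}.$$
Substitute $v_i=t_i(\log x)/14$. By \eqref{Psi} and dominated convergence, uniformly for $y\in[x/4,x]$,
$$\psi(y)\log x=1-L_1-\dots-L_5+o(1).$$
Here $L_i$ is the contribution of $D_i$: a term $\Sigma(D)$ in $j$ variables gives $\int_Db(14-s_j,t_j)\,d\mathbf t/(t_1\cdots t_j)$, and $\Sigma_1(D)$ gives the same integral with $b(14-s_j,1)$. We use the standard facts that $\omega(v)=1/v$ on $[1,2]$ and $1/2\le\omega(v)<0.568$ for $v\ge2$. They show that $b(s,y)\ge7/y$ if $s\ge y$, that $b(s,y)\le28/(3y)$ if $s\ge3y/2$, and that $b(s,y)\le8/y$ if $s\ge2y$.

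In $L_1$, Buchstab's identity shows that the integral over $9-t_1<t_2<t_1$ equals $b(14-t_1,9-t_1)-b(14-t_1,t_1)\le8/(9-t_1)-7/4$. The integral over the other range of $t_2$ is at most $16/(9-t_1)-8/(8-t_1)$. Therefore
$$L_1\le\frac16\int_6^7\Big(\frac{24}{9-t}-\frac8{8-t}-\frac74\Big)dt=\frac16\Big(24\log\frac32-8\log2-\frac74\Big)<0.407.$$
On $D_2$ we have $14-s_2\ge3t_2/2$, so
$$L_2\le\frac{28}3\int_3^4\int_{6-t_1}^{t_1}\frac{dt_2\,dt_1}{t_1t_2^2}=\frac{28}3\Big(\frac{\log2}6-\frac1{12}\Big)<0.301.$$
The set $\{t_1>\dots>t_k>t,\ s_k<s\}$ has volume $(s-kt)_+^k/k!^2$. So for $j=3,4,5$ the volume of $D_j$ is
$$\frac1{(j-1)!^2}\int_1^\infty\Big((5-(j-1)t)_+^{j-1}-(6-jt)_+^{j-1}\Big)dt=\frac{(6-j)^j}{(j-1)\,j!^2},$$
which equals $3/8$, $1/108$ and $1/57600$ respectively. On $D_3$ we have $t_1t_2\ge t_3\max(t_3,6-2t_3)\ge4$ and $(8-7/t_3)/t_3\le16/7$. Hence $L_3\le\frac47\cdot\frac38<0.215$. On $D_4$ we have $t_1t_2t_3t_4\ge s_4-3>3$, so $L_4\le8/324<0.025$. Finally $L_5\le8/57600<0.001$. Thus $L_1+\dots+L_5<0.95$, which completes the proof.
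\end{proof}

\section{Proving the main results}\label{sec:proof}
We first combine the estimates that depend on GRH.

\begin{lemma}\label{asymptotic}
Assume GRH. Suppose that $|S|\ge X^{5/7+\delta}$ for a fixed $\delta>0$, and let $Y=X^{1/20}$. There is $c_1=c_1(\kappa,\delta)>0$ such that
$$\av g_\xi=\av{v\Lambda_Y}_\xi+O(X^{-c_1})$$
for all $\xi$ and every decomposable almost-prime weight $g$ with density $v$.
\end{lemma}
\begin{proof}
Let $0<\eta\le1/200$ be small in terms of $\kappa$. We start from \eqref{inversion} and discard $\mfr m$ by Proposition~\ref{minor}. On the arc of $\mfr M$ around $a/q$, the estimate \eqref{major sup} with $T=Q_0/q$ allows us to replace $\widehat g$ by $P_q$, with a pointwise error $\lsim X^{5/7}$. If $q>X^{1/3}$ then $P_q\lsim X^{2/3}$. Since $\int\widehat F\le X^{-5/7-\delta}$, we obtain
$$\av g_\xi=\sum_{q\le X^{1/3}}\int_{|\beta|\le X^{\eta-1}}P_q(\beta)e(\beta)\av{c_q}_{\xi+\beta}\,d\beta+O(X^{-\delta/3}).$$
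By Lemma~\ref{tail}, the terms with $q>Y$ contribute $\lsim X^{\eta-c}$, where $c>0$ depends only on $\kappa$. If $q\le Y$, then $q$ is coprime to every $n$ in the support of $g$, so $P_q(\beta)=\mu(q)\widehat g(\beta)/\phi(q)$. By Lemma~\ref{tail} again, replacing $\widehat g$ by $\widehat v$ costs $\lsim X^{\eta-1/40}$. We may then extend the integral to $\mb T$ with a negligible error, and by \eqref{inversion} the result is $\av{v\Lambda_Y}_\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counting}]
We may assume that $\eps<1/2$. Let $\kappa=\eps/4$, and let $S\subseteq A$ be given by Lemma~\ref{find}. Then $|S|\ge X^{\vartheta+\eps/2}$. Let $0<\eps_1\le\eps/8$ be sufficiently small. It suffices to find $x$ such that
\begin{equation}\label{goal}
X^{-\eps_1}\lsim\av{w_x1_{\mathcal P}}_0,
\end{equation}
because the number of pairs is at least $|S|^2\av{w_x1_{\mathcal P}}_0$, and $|S|^2\ge|A|^2/(4N^{\eps/2})$.

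Assume first $\mathrm H(\sigma)$. Let $Y=X^{1/5}$, and take $x$ and $\xi$ from Proposition~\ref{main term}, so that $|\av{w_x\Lambda_Y}_\xi|\ge X^{-\eps_1}$. Apply Proposition~\ref{approximant} with $\eta=\eps/4$. We bound the contribution of $E$ pointwise and the rest by \eqref{inversion}, and find that
$$\av{w_x\Lambda}_\xi-\av{w_x\Lambda_Y}_\xi\lsim X^{-\eps(1-\sigma)}+X^{-\eps/4}.$$
Hence $\av{w_x\Lambda}_0\ge|\av{w_x\Lambda}_\xi|\gg X^{-\eps_1}$. The proper prime powers contribute $\lsim X^{1/2}/|S|$, and \eqref{goal} follows.

Assume now GRH. Let $\delta=\eps/2$, $Y=X^{1/20}$ and $\eps_1<c_1$, and again take $x$ and $\xi$ from Proposition~\ref{main term}. As $\Psi$ may be negative, we remove the twist by $\xi$ with the help of a non-negative model. Fix a smooth $V\ge0$ supported in $(1/2,1)$ with $\int V(y)\,dy/y=1$, and put
$$\Theta(n):=\sum_{p_1p_2=n}V(p_1/X^{1/3})\log p_1\log p_2.$$
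For every tame $u$, the function $u\Theta$ is an almost-prime weight of Type II. Replacing the sums over primes by integrals, as in Section~\ref{sec:sieve}, shows that it has density $u$. In particular $w_x\Psi$ and $w_x\psi\Theta$ have the same density. By Proposition~\ref{minorant} and three applications of Lemma~\ref{asymptotic},
\begin{align*}
\av{w_x1_{\mathcal P}}_0\ge\av{w_x\Psi}_0&=\av{w_x\psi\Theta}_0+O(X^{-c_1})\\
&\ge\frac{|\av{w_x\Theta}_\xi|}{25\log x}-O(X^{-c_1})\ge\frac{|\av{w_x\Lambda_Y}_\xi|}{25\log x}-O(X^{-c_1}).
\end{align*}
This gives \eqref{goal}. The proof of Theorem~\ref{counting} is complete, and Theorems~\ref{main1} and~\ref{main2} follow.
\end{proof}

\end{document}
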